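\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\qedbox}{\hspace*{\fill}$\Box$}
\newenvironment{proof}{\noindent{\bf Proof}.}{\qedbox\par\medskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1}.}{\qedbox\par\medskip}
\newcommand{\p}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\Tmix}{T_{mix}}
\newcommand{\Trel}{T_{rel}}
\newcommand{\tv}{d_{TV}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\title{Cutoff for the Ising Model on Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

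\begin{document}
\maketitle

\begin{abstract}
We determine the relaxation time and the mixing time of the Glauber dynamics
for the Ising model on $G_{n,d/n}$, each up to a factor $1+o(1)$, in the whole
high temperature phase $d\tanh\beta<1$. Both were known to be
$\exp(\Theta(\ln n/\ln\ln n))$, by a theorem of E.~Mossel and A.~Sly. We show
that the constant in the exponent is $\ln\cosh\beta$, and that the relaxation
time is asymptotic to an explicit function of the maximum degree. The chain has
cutoff, with a Gaussian profile, at a deterministic time which exceeds the
relaxation time by a factor of order $\ln\ln n$.
\end{abstract}

\section{Introduction}

Let $G$ be a finite graph with vertex set $V$. The Ising model on $G$, with
inverse temperature $\beta>0$ and fields $h\in\mathbb{R}^V$, is the probability
measure on $\{-1,1\}^V$ given by
\[
\mu(\sigma)\propto\exp\Big(\beta\sum_{uv\in E(G)}\sigma_u\sigma_v+
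\sum_{v\in V}h_v\sigma_v\Big).
\]
The fields are zero unless we say otherwise. In the {\em Glauber dynamics},
each vertex resamples its spin at rate one from its conditional distribution
given the other spins. We write $P_t$ for the transition kernel of this chain.
It is reversible with respect to $\mu$, and its Dirichlet form is
\[
\Dir(f)=\sum_{v\in V}\ex_\mu\big[\Var_\mu(f\mid\sigma_{V-v})\big].
\]
The {\em relaxation time} $\Trel$ is the maximum of $\Var_\mu(f)/\Dir(f)$ over
non-constant $f$, that is, the inverse of the spectral gap. With $\tv$ denoting
total variation distance, the {\em mixing time} is defined by
\[
\delta(t)=\max_x\tv(P_t(x,\cdot),\mu),\qquad
\Tmix(\eps)=\inf\{t:\ \delta(t)\le\eps\}.
\]
A sequence of chains has {\em cutoff} if $\Tmix(\eps)/\Tmix(1-\eps)\to1$ for
every $\eps\in(0,1)$.

Suppose first that $G$ is a star with centre $v$ and $D$ leaves. The leaves
tend to agree with $v$, and then they hold it in place. Let $\Sigma_D$ be a sum
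of $D$ independent uniform signs. The law of the spins of the leaves has density
$\cosh(\beta\Sigma_D)/(\cosh\beta)^D$ with respect to the uniform measure, and
given these spins $\sigma_v$ has variance $\sech^2(\beta\Sigma_D)$. So
$\Dir(\sigma_v)$ is equal to
\begin{equation}\label{gamma}
\gamma_D:=\frac{\ex[\sech(\beta\Sigma_D)]}{(\cosh\beta)^D}
=(1+o(1))\sqrt{\frac{2}{\pi D}}\;(\cosh\beta)^{-D}
\sum_{j\in\mathbb{Z},\ j\equiv D\ (\mathrm{mod}\ 2)}\sech(\beta j),
\end{equation}
where the estimate, for $D\to\infty$, follows from Stirling's formula and
dominated convergence. Thus the star has $\Trel\ge1/\gamma_D$. We note that
$\gamma_D$ is non-increasing in $D$, since revealing one more leaf cannot
increase the expected conditional variance of $\sigma_v$.

Our subject is the random graph $G_{n,p}$ with $p=d/n$, where $d>0$ is fixed.
We write a.a.s.\ (asymptotically almost surely) for ``with probability tending
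to one as $n\to\infty$''. The maximum degree $\Delta$ of this graph is a.a.s.\
$(1+o(1))\ln n/\ln\ln n$, and Mossel and Sly observed in~\cite{MS09} that its
stars slow the dynamics down at every temperature. In~\cite{MS13} they proved
that if $d\tanh\beta<1$, then a.a.s.\ both $\Trel$ and $\Tmix$ lie between
\begin{equation}\label{MSbounds}
n^{c/\ln\ln n}\quad\mbox{and}\quad n^{C/\ln\ln n},
\end{equation}
for some positive constants $c$ and $C$ depending on $d$ and $\beta$. The
condition on $\beta$ is sharp. The mixing time is exponential in $n$ when
$d\tanh\beta>1$ (see~\cite{DM,MS13}), and Prodromidis and Sly~\cite{PS1,PS2}
have recently given polynomial upper and lower bounds when $d\tanh\beta=1$.
Rapid mixing is also known for other spin systems on $G_{n,p}$; see for
example~\cite{EF,LMRW}. For the ferromagnetic model at high temperature, however,
we know of no improvement on~(\ref{MSbounds}). These bounds leave open the first
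order term of $\ln\Tmix$, and the much finer question of cutoff.

We settle both questions. First, the bound given by a single star is
asymptotically exact.

\begin{theorem}\label{relax}
Fix $d,\beta>0$ with $d\tanh\beta<1$. Then a.a.s.\ the Glauber dynamics on
$G_{n,d/n}$ satisfies $\Trel=(1+o(1))/\gamma_\Delta$.
\end{theorem}

The mixing time is larger, because there are many vertices whose degree is close
to $\Delta$ and we have to wait for all of them. Set
\[
\nu_D=ne^{-d}\frac{d^D}{D!},\qquad D_n=\max\{D:\ \nu_D\ge1\},\qquad
t_n=\max_{0\le D\le D_n}\frac{\ln\nu_D}{2\gamma_D}.
\]

\begin{theorem}\label{cutoff}
Fix $d,\beta>0$ with $d\tanh\beta<1$. For every $\eps\in(0,1)$, a.a.s.\ the
Glauber dynamics on $G_{n,d/n}$ satisfies
\[
\Tmix(\eps)=t_n+O(\Trel)\qquad\mbox{and}\qquad t_n=\Theta(\Trel\ln\ln n).
\]
In particular it has cutoff. Furthermore, with
$Q(t)=\sum_{v\in V}\exp(-2\gamma_{\deg(v)}t)$, a.a.s.
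\begin{equation}\label{profile}
\sup_{t\ge0}\Big|\delta(t)-\erf\big(\sqrt{Q(t)/8}\big)\Big|=o(1).
\end{equation}
\end{theorem}

So both $\Trel$ and $\Tmix(\eps)$ are $n^{(\ln\cosh\beta+o(1))/\ln\ln n}$,
whatever the value of $d$. The upper bound of~\cite{MS13} allows arbitrary
fields, and we obtain the best constant in that setting too.

\begin{theorem}\label{fields}
Fix $d,\beta>0$ with $d\tanh\beta<1$. Then a.a.s., for all choices of the fields
simultaneously, the Glauber dynamics on $G_{n,d/n}$ satisfies
$\Tmix(n^{-2})\le(\cosh\beta)^\Delta\exp((\ln n)^{3/4})$.
\end{theorem}

Cutoff for the Ising model was proved by Lubetzky and Sly on lattices and on
other graphs of subexponential growth~\cite{LS13,LS14}, and on arbitrary graphs
when $\beta\Delta$ is less than a small constant~\cite{LS17}. None of these
results applies to $G_{n,d/n}$ at a fixed temperature. As in~\cite{LS13,LS14},
we reduce the chain to a product of local chains. There, distant regions are
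nearly independent because information has no time to travel between them. Here
the mixing time is far larger than the diameter, so we need a different
argument. We show that each vertex of nearly maximum degree is surrounded by a
sphere whose spins, after a short initial period, are unaffected both by that
vertex and by the distant part of the graph. These vertices then behave as
independent two-state chains. The form of $t_n$ is the familiar one for a
product of chains with unequal rates; see~\cite{BLY}.

We end the introduction with the tools that we need. We write $B(v,r)$ and
$\partial B(v,r)$ for the sets of vertices at distance at most $r$ and exactly
$r$ from $v$, and $B(A,r)=\bigcup_{v\in A}B(v,r)$. Paths have no repeated
vertices.

All our processes are built from the same {\em updates}. These are triples
$(v,t,U)$, where for each $v$ the times $t$ form a rate one Poisson process on
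$\mathbb{R}$ and the marks $U$ are uniform on $[0,1]$, all independently. The
update sets the spin at $v$ to $+1$ if $2U\le1+\tanh(h_v+\beta S)$, where $S$ is
the current sum of the spins of the neighbours of $v$, and to $-1$ otherwise. A
process {\em follows the updates on} $A$ if its spins in $A$ evolve by this
rule, whatever the other spins do. The rule is monotone: if two processes follow
the updates on $A$, are ordered initially, and remain ordered outside $A$, then
they remain ordered on $A$. Freezing the spins outside $A$ gives the dynamics on
the induced subgraph $G[A]$ with suitable fields. The following is Theorem~3
of~\cite{MS13}.

\begin{theorem}[Mossel and Sly]\label{MS}
Consider the Ising model with arbitrary fields on a graph with $N\ge2$ vertices.
Let $R,T,X\ge1$ and suppose that for every vertex $v$:
\begin{enumerate}
\item $|B(v,R)|\le X$;
\item for every boundary condition on $\partial B(v,R)$, the dynamics on
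$B(v,R-1)$ has $\Tmix(1/(2e))\le T$;
\item $\sum_{u\in\partial B(v,R)}a_u\le1/4$, where $a_u$ is the largest change
in $\mu(\sigma_v=1\mid\sigma_{\partial B(v,R)})$ that can be caused by changing
the spin at $u$ alone.
\end{enumerate}
Then the chains started from all plus and all minus, with the same updates,
agree by time $T\lceil\ln(8X)\rceil(3+\log_2N)$ with probability at least $7/8$.
\end{theorem}

We use the standard inequality (see~\cite{LP})
\begin{equation}\label{relmix}
e^{-t/\Trel}\le2\delta(t),
\end{equation}
and Hoeffding's inequality: a sum of $D$ independent signs falls below its mean
by $x$ or more with probability at most $e^{-x^2/(2D)}$. Lastly, we need a
special case of an estimate for product measures from~\cite{LS14}.

\begin{proposition}\label{product}
Consider a sequence of product measures on cubes $\{-1,1\}^H$, with means
$(m_v)_{v\in H}$ satisfying $\max_v|m_v|\to0$. Their total variation distance
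from the uniform measure is $\erf\big(\sqrt{\sum_vm_v^2/8}\big)+o(1)$.
\end{proposition}
\begin{proof}
Passing to a subsequence, assume that $\sum m_v^2\to a\in[0,\infty]$. If
$a=\infty$, Chebyshev's inequality for $\sum m_v\sigma_v$ shows that the
distance tends to one. Otherwise, under the uniform measure
$\Lambda=\sum\ln(1+m_v\sigma_v)$ converges in law to a normal variable with mean
$-a/2$ and variance $a$. The distance is $\ex[(1-e^\Lambda)_+]$, which therefore
tends to $\erf(\sqrt{a/8})$.
\end{proof}

In Section~\ref{Reduction} we state the lemmas on which the three theorems rest
and deduce the theorems from them. Section~\ref{Facts} contains the properties
of $G_{n,p}$ that we use. The lemmas concerning the dynamics are proved in
Sections~\ref{Bulk}--\ref{Decouple}.

\section{The Reduction to the Hubs}\label{Reduction}

From now on $G=G_{n,d/n}$, $n$ is large, and
\[
\theta=\tanh\beta,\qquad b=\cosh\beta,\qquad L=\frac{\ln n}{\ln\ln n}.
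\]
By Stirling's formula $D_n=(1+o(1))L$. We fix $\kappa$ with
$\max\{d,1\}<\kappa<1/\theta$ and set $\rho=\kappa\theta<1$. Constants may depend
on $d$ and $\beta$, and $c$ denotes a positive constant which may change from
line to line. A quantity is {\em negligible} if it is $O(e^{-cL})$, uniformly in
any vertices, times and configurations involved. An event is {\em very likely}
if its complement has negligible probability. A sum of $e^{o(L)}$ negligible
terms is negligible.

Let $N_D$ be the number of vertices of degree $D$.

\begin{lemma}\label{degrees}
A.a.s.\ $|\Delta-D_n|\le1$, and $|N_D-\nu_D|\le\nu_D/2+\ln\ln n$ for every
$D\le D_n+1$.
\end{lemma}

Since $\nu_{D_n+1}<1$ and $\nu_{D-1}/\nu_D=D/d$, it follows that
\begin{equation}\label{counts}
\nu_{D_n-j}\le(\ln n)^{j+1},\qquad N_{D_n-j}\le(\ln n)^{j+2}
\qquad(-1\le j\le D_n).
\end{equation}
We call a vertex a {\em hub} if its degree is at least $D_n-(\ln n)^{4/5}$, and
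let $H$ be the set of hubs. By~(\ref{counts}) and~(\ref{gamma}), a.a.s.
\[
|H|=e^{o(L)}\qquad\mbox{and}\qquad\gamma_{\deg(v)}=b^{-L+o(L)}
\quad\mbox{for all }v\in H.
\]
We shall look at each hub on four scales. Let $r_0=0$ and, for $0\le i\le3$, let
$r_{i+1}$ be the least integer such that
\begin{equation}\label{radii}
\kappa^{r_i}\rho^{r_{i+1}-r_i}\le b^{-3L}.
\end{equation}
Then $r_1<r_2<r_3<r_4$, and all four are $\Theta(L)$.

\begin{lemma}\label{isolated}
There is a sequence $M_n=o(L)$ such that a.a.s., for every hub $v$, the ball
$B(v,2r_4)$ induces a tree and all its vertices other than $v$ have degree at
most $M_n$ in $G$.
\end{lemma}

In particular the balls $B(v,r_4)$, $v\in H$, are disjoint. The next lemma says
that no part of $G$ is much slower than a star on its largest degree. Set
\[
\tau(M)=b^M\exp\big((\ln n)^{3/4}\big).
\]

\begin{lemma}\label{bulk}
A.a.s.\ the following holds for every $M\ge0$, every set $A$ of vertices of
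degree at most $M$, and all fields on $A$. The dynamics on $G[A]$ has
$\delta(\tau(M))\le n^{-2}$, and hence $\Trel\le\tau(M)$.
\end{lemma}

Theorem~\ref{fields} is the case $A=V$. We shall use three time scales:
\[
s=\tau(M_n),\qquad t_-=\tau\big(D_n-(\ln n)^{4/5}\big),\qquad t_+=b^{2L}.
\]
Note that $s=e^{o(L)}$, that $t_-=b^{L+o(L)}$, and that $t_-=o(1/\gamma_{D_n})$.

For a hub $v$, consider the zero field dynamics on the tree
$\Gamma_v=G[B(v,r_2)]$ alone. Let $\lambda_v$ be its spectral gap, and let
$C_v(t)$ be the expected product of the spins of $v$ at times $0$ and $t$ when
this chain is stationary.

\begin{lemma}\label{hub}
A.a.s.\ every hub $v$ satisfies $\lambda_v=(1+O(L^{-1/4}))\gamma_{\deg(v)}$, and
$|C_v(t)-e^{-\lambda_vt}|$ is negligible for all $t\ge0$.
\end{lemma}

The last two lemmas concern the dynamics on the whole of $G$. Whatever the
starting state, every hub soon commits itself to a spin.

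\begin{lemma}\label{settle}
A.a.s.\ there is a set $\Omega_0$ of configurations with the following
properties. From any starting state, the chain is very likely to be in
$\Omega_0$ at time $s$. From any starting state in $\Omega_0$, it is very likely
that no hub changes its spin during $[0,s]$.
\end{lemma}

From then on the hubs evolve independently, and they carry all that the chain
remembers. Let $\pi_t^y$ be the product measure on $\{-1,1\}^H$ with means
$y_ve^{-\lambda_vt}$, and let $\pi_\infty$ be the uniform measure. An {\em
extension kernel} is a Markov kernel $\Psi$ from $\{-1,1\}^H$ to $\{-1,1\}^V$
such that $\Psi(\zeta,\cdot)$ is supported on configurations which equal $\zeta$
on $H$. Such a kernel preserves total variation distances.

\begin{lemma}\label{reduce}
A.a.s., for every $t\in[t_-,t_+]$ there is an extension kernel $\Psi_t$ such
that $\tv(P_t(y,\cdot),\pi^y_t\Psi_t)$ is negligible for all $y\in\Omega_0$.
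\end{lemma}

Let us draw the consequence that we need. We write $\approx$ between numbers, or
measures, whose distance is negligible. By stationarity and Lemma~\ref{settle},
$\mu(\Omega_0)\approx1$. Averaging Lemma~\ref{reduce} over $y$ therefore gives
\[
\mu\approx\bar\pi_t\Psi_t,\qquad\mbox{where }\bar\pi_t=\sum_y\mu(y)\pi_t^y.
\]
So the marginal $\mu_H$ of $\mu$ on $H$ satisfies $\mu_H\approx\bar\pi_t$ for
every $t\in[t_-,t_+]$. At $t=t_+$ all the means $e^{-\lambda_vt}$ are
negligible, so $\mu_H\approx\pi_\infty$. Hence $\mu\approx\pi_\infty\Psi_t$ for
every $t\in[t_-,t_+]$, and for $y\in\Omega_0$ we obtain
\[
\tv(P_t(y,\cdot),\mu)\approx\tv(\pi^y_t,\pi_\infty)=:F(t).
\]
By symmetry $F(t)$ does not depend on $y$. From an arbitrary state we first run
the chain for time $s$, and $|F(t-s)-F(t)|\le s\sum_{v\in H}\lambda_v\approx0$.
Therefore
\begin{equation}\label{main}
\delta(t)\approx F(t)\qquad(2t_-\le t\le t_+).
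\end{equation}
We can now prove the two main theorems.

\medskip
\begin{proofof}{Theorem \ref{relax}}
Let $v$ have degree $\Delta$ and let $t=1/\gamma_\Delta$, which lies in
$[t_-,t_+]$. Under $\mu$ the spin $\sigma_v$ has mean zero and variance one. So
by the spectral theorem and Lemmas~\ref{reduce} and~\ref{hub},
\[
e^{-t/\Trel}\ge\ex_\mu[\sigma_vP_t\sigma_v]\approx e^{-\lambda_vt}=e^{-1+o(1)}.
\]
Thus $\Trel\ge(1-o(1))/\gamma_\Delta$.

Conversely, let $c_0>0$ be such that the error in~(\ref{main}) is
$O(e^{-c_0L})$, and take $t=c_0L/\gamma_\Delta\in[2t_-,t_+]$. As $\gamma_D$ is
non-increasing, every hub has $\lambda_v\ge(1-o(1))\gamma_\Delta$. Hence
\[
\delta(t)\le\sum_{v\in H}e^{-\lambda_vt}+O(e^{-c_0L})\le e^{-(c_0-o(1))L},
\]
and~(\ref{relmix}) gives $\Trel\le(1+o(1))/\gamma_\Delta$.
\end{proofof}

\begin{proofof}{Theorem \ref{cutoff}}
Let $w_n=1/\gamma_{D_n}$. By~(\ref{gamma}),
$\gamma_D=\Theta(b^{-D}(D+1)^{-1/2})$. So $\gamma_{D_n-j}\ge cb^j/w_n$ for
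$-1\le j\le D_n$, and $\gamma_{D_n-j}=\Theta(1/w_n)$ for bounded $j$. In
particular $\Trel=\Theta(w_n)$. By~(\ref{counts}),
\[
\frac{\ln\nu_{D_n-j}}{2\gamma_{D_n-j}}=O\big((j+1)b^{-j}w_n\ln\ln n\big)
\qquad(0\le j\le D_n),
\]
while $\nu_{D_n-1}\ge D_n/d$. Hence $t_n=\Theta(w_n\ln\ln n)$.

It follows that for $t\ge t_n/2$ we have
\begin{equation}\label{small}
\exp(-\gamma_{D_n-j}t)\le(\ln n)^{-cb^j}\qquad(-1\le j\le D_n).
\end{equation}
Comparing this with~(\ref{counts}), we find a constant $J$ such that, for
$t\ge t_n/2$, the vertices of degree less than $D_n-J$ contribute $o(1)$ both to
$Q(t)$ and to $\sum_{v\in H}e^{-2\lambda_vt}$. If $t\le2t_n$, each remaining
vertex has $\gamma_{\deg(v)}t=O(\ln\ln n)$, so
$\lambda_vt=\gamma_{\deg(v)}t+o(1)$ by Lemma~\ref{hub}. Thus, uniformly for
$t\in[t_n/2,2t_n]$,
\[
\sum_{v\in H}e^{-2\lambda_vt}=(1+o(1))Q(t)+o(1),\qquad
\max_{v\in H}e^{-\lambda_vt}=o(1).
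\]
By~(\ref{main}) and Proposition~\ref{product}, the estimate~(\ref{profile})
holds on this interval.

Now fix $a>0$. We have $\nu_De^{-2\gamma_Dt_n}\le1$ for all $D$, with equality
for some $D\le D_n$. By~(\ref{small}), the term $\ln\ln n$ in
Lemma~\ref{degrees} changes $N_De^{-2\gamma_Dt}$ by $o(1)$ when $t\ge t_n/2$. So
\[
Q(t_n+aw_n)\le\tfrac32(J+2)e^{-ca}+o(1),\qquad
Q(t_n-aw_n)\ge\tfrac12e^{ca}-o(1).
\]
Taking $a$ large in terms of $\eps$ gives $|\Tmix(\eps)-t_n|\le aw_n$. These
bounds also show that $Q(t_n/2)\to\infty$ and $Q(2t_n)\to0$. As $\delta$ and $Q$
are non-increasing, (\ref{profile}) extends to all $t\ge0$.
\end{proofof}

\section{Some Local Properties of $G_{n,p}$}\label{Facts}

\begin{proofof}{Lemma \ref{degrees}}
The expected number of vertices of degree at least $D$ is at most
$nd^D/D!=e^d\nu_D$. This is $o(1)$ for $D=D_n+2$, so a.a.s.\ $\Delta\le D_n+1$.
For $D\le D_n+1$, the binomial formula gives
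\[
\ex[N_D]=\nu_D\big(1+O(\ln^2n/n)\big),\qquad
\ex[N_D(N_D-1)]=\nu_D^2\big(1+O(\ln^2n/n)\big),
\]
where for the second estimate we condition on whether the two vertices are
adjacent. By Chebyshev's inequality, the bound on $N_D$ fails with probability
\[
O\left(\frac{\nu_D}{(\nu_D+\ln\ln n)^2}+\frac{\ln^2n}{n}\right).
\]
We have $\nu_D=\Theta(n)$ for $D<2d$ and $\nu_{D+1}\le\nu_D/2$ for $D\ge2d$, so
these probabilities sum to $O(1/\ln\ln n)$. Finally, as
$\nu_{D_n-1}\ge D_n/d$, the bound on $N_{D_n-1}$ implies $\Delta\ge D_n-1$.
\end{proofof}

To show that large degrees do not occur close together we take a first moment
over the trees which join them. Fountoulakis and Reed~\cite{FR} bound the total
degree of a connected set in the same way. By Cayley's formula, $G$ contains on
average at most $\binom nkk^{k-2}p^{k-1}\le n(e\kappa)^k$ trees on $k$ vertices.
So the expected number of pairs $(T,W)$, where $T$ is a tree in $G$ with $O(L)$
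vertices and $W\subseteq V(T)$, is at most $n^{1+o(1)}$. Given that $T$ is
present, the probability that at least $x$ other edges meet $W$ is at most
\begin{equation}\label{extra}
\binom{n|W|}{x}p^x\le\left(\frac{ed|W|}{x}\right)^x.
\end{equation}
If $|W|\le2$ and $x=(a+o(1))L$ with $a>0$ fixed, this bound is $n^{-a+o(1)}$.
Also, the probability that $j$ other edges have both ends in $V(T)$ is at most
$n^{-j+o(1)}$, for $j=1,2$.

\medskip
\begin{proofof}{Lemma \ref{isolated}}
Fix $\eta>0$. Suppose that a hub $v$ is within distance $2r_4$ of another vertex
$u$ of degree at least $\eta L$. Take $T$ to be a shortest path between them and
$W=\{u,v\}$. At least $(1+\eta-o(1))L$ other edges meet $W$, so the expected
number of such pairs $(T,W)$ is at most $n^{-\eta+o(1)}$. As $\eta$ is
arbitrary, this gives the sequence $M_n$.

If $B(v,2r_4)$ spans an edge $e$ outside its breadth-first search tree, let $T$
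be the union of the tree paths from $v$ to the ends of $e$. The edge $e$ does
not meet $v$, and at least $(1-o(1))L$ edges outside $T$ do. The expected number
of such structures is at most $n^{1+o(1)}\cdot n^{-1+o(1)}\cdot n^{-1+o(1)}=o(1)$.
\end{proofof}

Let $R=\lceil(\ln n)^{1/5}\rceil$, and call a vertex {\em heavy} if its degree
exceeds $\sqrt{\ln n}$.

\begin{lemma}\label{balls}
A.a.s.\ every ball of radius $R$ spans at most one cycle and contains at most
$\sqrt{\ln n}$ heavy vertices.
\end{lemma}
\begin{proof}
A ball with two edges outside its breadth-first search tree contains a tree on
at most $4R+1$ vertices which spans two other edges. The expected number of
these is at most $n^{-1+o(1)}$.

A set $W$ of $m=\lceil\sqrt{\ln n}\rceil$ heavy vertices in a ball lies in a
tree with at most $mR=o(L)$ edges. At least $(\ln n)/2$ edges meet $W$, and so
at least $(\ln n)/3$ edges outside the tree do. By~(\ref{extra}) this has
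probability $n^{-\omega(1)}$.
\end{proof}

\begin{lemma}\label{paths}
A.a.s., for every vertex $v$ and every $j\ge0$, at most $\kappa^j\ln^2n$ paths
of length $j$ start at $v$. In particular $|B(v,r)|\le\kappa^r\ln^3n$ for all
$r\ge0$.
\end{lemma}
\begin{proof}
Choose $\kappa_0$ with $\max\{d,1\}<\kappa_0<\kappa$, and put
$a_j=C\kappa_0^j\ln n$. Explore $G$ from $v$ one level at a time. If
$|\partial B(v,j)|\le a_j$, then the size of the next level is dominated by a
binomial variable of mean at most $da_j$. By the Chernoff bound it exceeds
$a_{j+1}$ with probability at most $n^{-3}$, when the constant $C$ is large. So
a.a.s.\ $|B(v,j)|=O(\kappa_0^j\ln n)$ for all $v$ and all $j\le R$.

In a graph with at most one cycle, two vertices are joined by at most two paths.
So by Lemma~\ref{balls}, for $j\le R$ there are $O(\kappa_0^j\ln n)$ paths of
length $j$ from any vertex. This is at most $\kappa^j\ln^2n$, and for $j=R$ it
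is at most $\kappa^R$. A longer path can be cut into pieces of length $R$ and
one shorter piece, and the lemma follows.
\end{proof}

Finally we show that most neighbours of a hub are ordinary. Let $\ell$ and $K$
be positive integers. For a neighbour $u$ of a hub $v$, let $T_u$ be the ball of
radius $\ell$ about $u$ in $G-v$, and let $z_u$ be the number of its vertices at
depth $\ell$. By Lemma~\ref{isolated} the $T_u$ are disjoint trees. We say that
$u$ is {\em tame} if
\[
|T_u|\le K\qquad\mbox{and}\qquad2\beta\theta^{\ell-1}z_u\le\theta/4.
\]

\begin{lemma}\label{tame}
There are constants $\ell$ and $K$ such that a.a.s.\ every hub $v$ has at most
$\theta\deg(v)/8$ neighbours which are not tame.
\end{lemma}
\begin{proof}
Fix $v$ and condition on its neighbours $u_1,\dots,u_D$. Grow a breadth-first
search tree of depth $\ell$ from each $u_i$ in turn, never entering $v$, another
$u_j$ or an earlier tree. If $B(v,2r_4)$ induces a tree, this produces the trees
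$T_{u_i}$. Given the earlier searches, the expected number of vertices found at
depth $j$ is at most $d^j$. By Markov's inequality, the $i$-th tree violates one
of the two conditions with conditional probability at most
\[
q_0=\frac1K\sum_{j=0}^\ell d^j+\frac{8\beta}{\theta^2}(d\theta)^\ell.
\]
As $d\theta<1$, we can choose $\ell$ and then $K$ so that
$2q_0^{\theta/8}\le1/e$. The probability of more than $\theta D/8$ violations is
then at most $2^Dq_0^{\theta D/8}\le e^{-D}$. Hubs have degree at least
$(1-o(1))L$, and their expected number is $e^{o(L)}$ by~(\ref{counts}) and the
first line of the proof of Lemma~\ref{degrees}. A union bound completes the
proof.
\end{proof}

For the rest of the paper $G$ is a fixed graph satisfying the conclusions of
Lemmas~\ref{degrees}, \ref{isolated} and \ref{balls}--\ref{tame}. All
probabilities refer to the spins and the updates.

\section{Mixing at a Given Maximum Degree}\label{Bulk}

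In this section we prove Lemma~\ref{bulk} by checking the hypotheses of
Theorem~\ref{MS}. The third hypothesis is handled as in~\cite{MS13}, using a
known consequence of the recursion of Weitz~\cite{W}. We include the short
proof.

\begin{lemma}\label{influence}
Consider the Ising model with arbitrary fields on any graph, a set $A$ of
vertices, and two boundary conditions outside $A$ which differ only on a set
$W$. For $w\in A$, the two conditional expectations of $\sigma_w$ differ by at
most $2\beta\sum_P\theta^{|P|-1}$. Here $P$ ranges over the paths from $w$ to a
vertex of $W$, and $|P|$ is the number of edges of $P$.
\end{lemma}
\begin{proof}
For a model with fields $h$ and no boundary, put
$\Lambda_w(h)=\artanh\ex[\sigma_w]$. We claim that
\begin{equation}\label{weitz}
|\Lambda_w(h)-\Lambda_w(h')|\le\sum_u|h_u-h'_u|\sum_{P:\,w\to u}\theta^{|P|}.
\end{equation}
Let $u_1,\dots,u_k$ be the neighbours of $w$. We pass from $\sigma_w=-1$ to
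$\sigma_w=1$ by changing the field which $w$ exerts on one neighbour at a time.
The ratio of the partition functions telescopes, and we get
\[
\Lambda_w=h_w+\sum_{i=1}^k\artanh\big(\theta\tanh\Lambda^{(i)}_{u_i}\big).
\]
Here $\Lambda^{(i)}$ refers to the graph with $w$ deleted, with an additional
field $\beta$ at $u_j$ for $j<i$ and $-\beta$ at $u_j$ for $j>i$. The function
$x\mapsto\artanh(\theta\tanh x)$ is $\theta$-Lipschitz, so~(\ref{weitz}) follows
by induction on the number of vertices.

The two boundary conditions induce fields on $A$ which differ at $u$ by at most
$2\beta$ times the number of edges from $u$ to $W$. Since $\tanh$ is
$1$-Lipschitz, the lemma follows.
\end{proof}

For $U,W\subseteq V$, let $I(U,W)=\beta\sum_P\theta^{|P|-1}$, the sum being over
all paths of $G$ which start in $U$ and end in $W$. Counting these paths from
either end by Lemma~\ref{paths}, we have
\begin{equation}\label{I}
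I(U,W)\le\min\{|U|,|W|\}\,\rho^{\dist(U,W)}\ln^3n.
\end{equation}

The second hypothesis of Theorem~\ref{MS} is where the constant $\cosh\beta$
enters. For a graph $\Gamma$, let $T^*(\Gamma)$ be the supremum of $\Trel$ over
all fields. It is $1$ for a single vertex, and for a disjoint union it is the
maximum over the components. Moreover,
\begin{equation}\label{edge}
T^*(\Gamma)\le e^{2\beta}T^*(\Gamma')\quad\mbox{if $\Gamma'$ is obtained from
$\Gamma$ by deleting an edge.}
\end{equation}
Indeed, the ratio of the two measures varies by a factor of at most
$e^{2\beta}$. Both $\Var(f)$ and each term of $\Dir(f)$ are minima of
$\ex[(f-g)^2]$ over a class of functions $g$ which does not depend on the
measure, and~(\ref{edge}) follows. Deleting the edges at the root and using
induction, we see that a rooted tree of height $j$, with at most $m$ children
per vertex, has
\begin{equation}\label{crude}
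T^*\le e^{2\beta mj}.
\end{equation}
This is in the spirit of the cut-width bound of~\cite{BKMP}. It charges
$e^{2\beta}$ for each edge at the root, which is too much for us. The correct
price is $b$.

\begin{lemma}\label{star}
Let $\Gamma$ be a tree and $v$ a vertex of degree $D\ge1$ in it. Then
\[
T^*(\Gamma)\le6\,b^De^{4\beta\sqrt D}\,T^*(\Gamma-v).
\]
\end{lemma}

We prove this in the next subsection, and first use it.

\medskip
\begin{proofof}{Lemma \ref{bulk}}
The case $|A|\le1$ is trivial. Otherwise we apply Theorem~\ref{MS} to $G[A]$,
with $R$ as in Section~\ref{Facts} and $X=\kappa^R\ln^3n$. The first hypothesis
holds by Lemma~\ref{paths}. A path in $G[A]$ from the centre of a ball to its
boundary has length at least $R$. So by Lemmas~\ref{influence} and~\ref{paths},
$\sum_ua_u\le\rho^R\ln^3n=o(1)$, and the third hypothesis holds.

For the second, let $\Gamma$ be an induced subgraph of $G[A]$ contained in a
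ball $B(w,R)$ of $G$. Take a breadth-first search tree of this ball, rooted at
$w$. Delete from $\Gamma$ the edge outside this tree, if there is one, and the
edge from each heavy vertex to its parent. By Lemma~\ref{balls} we delete at
most $\sqrt{\ln n}+1$ edges. Each remaining component is a rooted tree of height
at most $R$ in which only the root can be heavy. The root has degree at most
$\min\{M,2L\}$. Combining (\ref{edge}), Lemma~\ref{star} and~(\ref{crude}), we
obtain
\[
T^*(\Gamma)\le b^M\exp\big(O(R\sqrt{\ln n})\big)
=b^M\exp\big(O((\ln n)^{7/10})\big).
\]

We must turn this into a bound on the mixing time which is uniform in the
fields. The graph $\Gamma$ has at most $X$ vertices and at most $X$ edges. Let
$\mu_\Gamma$ be its Ising measure and $\mu'$ the product measure with the same
fields. By time $\ln(20X)$ every vertex has been updated, with probability at
least $19/20$. Condition on update times for which this is so. Given the past,
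the last update at $u$ produces a specified spin with probability at most
$e^{2\beta\deg_\Gamma(u)}$ times its probability under $\mu'$. So the
conditional law of the configuration is at most
$e^{4\beta X}\mu'\le e^{6\beta X}\mu_\Gamma$. By contraction in $L^2$, after a
further time $t$ the distance from $\mu_\Gamma$ is at most
$1/20+e^{3\beta X-t/T^*(\Gamma)}$. Hence $\Tmix(1/(2e))=O(XT^*(\Gamma))$, and
the second hypothesis holds with $T=b^M\exp(O((\ln n)^{7/10}))$.

We apply the conclusion of Theorem~\ref{MS} in $\lceil\ln n\rceil$ consecutive
intervals of time. Their total length is less than $\tau(M)$. By monotonicity,
the chains from all starting states then agree except with probability
$8^{-\ln n}\le n^{-2}$. The bound on $\Trel$ follows from~(\ref{relmix}).
\end{proofof}

\subsection{The cost of one vertex}

\begin{proofof}{Lemma \ref{star}}
Fix the fields. Write a configuration as $(\sigma_v,y)$, let
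$p_\pm=\mu(\sigma_v=\pm1)$, and let $\mu_\pm$ be the law of $y$ given
$\sigma_v=\pm1$. Set
\[
\alpha(y)=\min\{\mu_+(y),\mu_-(y)\},\qquad\alpha=\sum_y\alpha(y).
\]
Given $f$, let $m_\pm$ be the mean of $f(\pm1,\cdot)$ under $\mu_\pm$, and put
$V_1=\ex[\Var(f\mid\sigma_v)]$ and $V_2=\ex[\Var(f\mid y)]$. Then
$\Var(f)=V_1+p_+p_-(m_+-m_-)^2$. With $\nabla f(y)=f(1,y)-f(-1,y)$, we have
\[
V_2=\sum_y\frac{p_+\mu_+(y)\,p_-\mu_-(y)}{p_+\mu_+(y)+p_-\mu_-(y)}\nabla f(y)^2
\ge p_+p_-\sum_y\alpha(y)\nabla f(y)^2.
\]
For every $y$,
\[
(m_+-m_-)^2\le3\big[(m_+-f(1,y))^2+\nabla f(y)^2+(f(-1,y)-m_-)^2\big].
\]
Multiplying by $p_+p_-\alpha(y)$ and summing gives
$\alpha p_+p_-(m_+-m_-)^2\le3(V_1+V_2)$. Now $V_2$ is the term of $\Dir(f)$
belonging to $v$, and $V_1$ is at most $T^*(\Gamma-v)$ times the sum of the
other terms. As $T^*\ge1$ for every graph, we conclude that
\[
\Var(f)\le\frac4\alpha(V_1+V_2)\le\frac4\alpha\,T^*(\Gamma-v)\,\Dir(f).
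\]
It remains to show that $\alpha\ge\frac34b^{-D}e^{-4\beta\sqrt D}$.

Let $S$ be the sum of the spins of the neighbours of $v$. Under the Ising
measure $\mu^{(0)}$ of $\Gamma-v$ these spins are independent, with means
$\tanh x_1,\dots,\tanh x_D$, say. Define
\[
\psi(z)=\sum_{i=1}^D\ln\frac{\cosh(x_i+z)}{\cosh x_i},\qquad
\mu^{(z)}=e^{zS-\psi(z)}\mu^{(0)},
\]
so that $\mu_\pm=\mu^{(\pm\beta)}$. Choose $z\in(-\beta,\beta)$ at which
$\psi'(z)$ equals the slope of the chord of $\psi$ over $[-\beta,\beta]$, and
let $g$ be the height of this chord above $\psi(z)$. For both signs,
\[
\frac{\mu_\pm}{\mu^{(z)}}=\exp\big(-g+(\pm\beta-z)(S-\psi'(z))\big).
\]
Under $\mu^{(z)}$, the sum $S$ has mean $\psi'(z)$ and variance at most $D$. So
$|S-\psi'(z)|\le2\sqrt D$ with probability at least $3/4$, and
$\alpha\ge\frac34e^{-g-4\beta\sqrt D}$.

Finally, integration by parts gives
\[
g=\int_{-\beta}^\beta k(t)\psi''(t)\,dt
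=\sum_{i=1}^D\int_{-\beta}^\beta k(t)\sech^2(x_i+t)\,dt,
\]
where $k$ vanishes at $\pm\beta$, is linear on either side of $z$, and has
$k(z)=(\beta^2-z^2)/(2\beta)\le\beta/2$. For $0\le a\le\beta/2$, the set
$\{k>a\}$ is an interval, possibly empty, of length at most $2\beta-4a$. The
integral of $\sech^2$ over any interval of that length is at most
$2\tanh(\beta-2a)$. Hence
\[
g\le D\int_0^{\beta/2}2\tanh(\beta-2a)\,da=D\ln b,
\]
as required.
\end{proofof}

\section{A Single Hub}\label{Single}

We now compute the rate at which a hub forgets its spin. In equilibrium a hub of
degree $D$ flips at rate exactly $\gamma_D/2$. As in transition state theory,
the issue is whether a flip is likely to be undone at once. It is not, because
the neighbours react before the hub is next updated. For this reason the shape
of $\Gamma_v$ does not affect the first order term.

\medskip
\begin{proofof}{Lemma \ref{hub}}
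Write $D=\deg(v)$ and $\gamma=\gamma_D$. In this proof $\mu$ and $\Dir$ refer to
$\Gamma_v$. Let $\mu_0$ be the zero field Ising measure on $\Gamma_v-v$, and $S$
the sum of the spins of the neighbours of $v$. Under $\mu_0$ these spins are
independent and uniform, and
\begin{equation}\label{density}
\mu(\sigma_v,y)=\frac{\mu_0(y)e^{\beta\sigma_vS(y)}}{2b^D}.
\end{equation}
So $\Dir(\sigma_v)=\gamma$, just as for the star, and $\lambda_v\le\gamma$.

If $f$ is orthogonal to both $1$ and $\sigma_v$, then
$\ex[f^2]=\ex[\Var(f\mid\sigma_v)]\le s\,\Dir(f)$, by Lemma~\ref{bulk} applied
to $\Gamma_v-v$. By the min-max principle, all eigenvalues of the Dirichlet form
after the first two, $0$ and $\lambda_v$, are at least $1/s$. Expand $\sigma_v$
in eigenfunctions. It has mean zero and norm one, and $\Dir(\sigma_v)=\gamma$,
so these higher eigenvalues have total weight at most $\gamma s$. Thus
\begin{equation}\label{auto}
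e^{-\lambda_vt}-\gamma s\le C_v(t)\le e^{-\lambda_vt}\qquad(t\ge0).
\end{equation}
As $\gamma s$ is negligible, it only remains to bound $\lambda_v$ from below.

In the state $(\sigma_v,y)$ the spin of $v$ flips at rate
$e^{-\beta\sigma_vS}/(2\cosh(\beta S))$. By~(\ref{density}), the stationary
chain makes this transition at rate $\mu_0(y)\sech(\beta S(y))/(4b^D)$. So flips
of $v$ occur at total rate $\gamma/2$. Just after a flip $\sigma_v$ is uniform,
and independently $y$ has the law $\hat\mu$ proportional to
$\mu_0\sech(\beta S)$. By~(\ref{gamma}), $\hat\mu\le O(\sqrt D)\mu_0$.

Put $s'=Ls$. Let $q$ be the probability that $v$ flips by time $s'$ when we
start with $\sigma_v=1$ and $y$ distributed as $\hat\mu$. In the stationary
chain, let $N$ count the flips of $v$ in $[0,s']$, and let $N'$ count those of
them which are followed by another within time $s'$. Then $\ex[N]=\gamma s'/2$.
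By the strong Markov property and symmetry, $\ex[N']=q\,\ex[N]$. Since
$N'\ge\max\{N-1,0\}$, the indicator of $\{N=1\}$ is at least $N-2N'$. Therefore
\[
1-C_v(s')=2\p[N\mbox{ is odd}]\ge\gamma s'(1-2q).
\]
On the other hand $1-C_v(s')\le\lambda_vs'+\gamma s$, by~(\ref{auto}). So
$\lambda_v\ge\gamma(1-2q-1/L)$, and it suffices to show that $q=O(D^{-1/4})$.

Until $v$ flips, the other spins evolve as the chain $Y$ on $\Gamma_v-v$ with
$v$ frozen at $+1$. This chain is independent of the updates at $v$. The
probability that $v$ is updated before time $D^{-1/4}$ is at most $D^{-1/4}$.
Hence
\begin{equation}\label{q}
q\le D^{-1/4}+O(\sqrt D)\int_{D^{-1/4}}^{s'}
\ex\left[\frac1{1+e^{2\beta S(Y_t)}}\right]dt,
\end{equation}
where $Y$ now starts from $\mu_0$. With this starting law, the spins $Y_t(u)$ of
the neighbours $u$ of $v$ are independent.

Let $Y^0$ be the stationary zero field chain on $\Gamma_v-v$ with the same
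initial state and updates as $Y$. Then $Y\ge Y^0$, so
$m_u(t):=\ex[Y_t(u)]\ge0$. If $u$ is tame, the sum $S_u$ of $Y^0_t$ over the
children of $u$ is symmetric and bounded by $K$. So
\[
m_u'(t)+m_u(t)\ge\ex[\tanh(\beta(S_u+1))]
=\ex[\tanh(\beta(S_u+1))-\tanh(\beta S_u)]\ge c,
\]
which gives $m_u(t)\ge c(1-e^{-t})$. By Lemma~\ref{tame},
$\ex[S(Y_t)]\ge cD\min\{t,1\}$. By Hoeffding's inequality the integrand
in~(\ref{q}) is at most $2\exp(-cD\min\{t,1\}^2)$. The integral is therefore at
most $2e^{-c\sqrt D}+2s'e^{-cD}$. As $s'=e^{o(D)}$, we obtain $q=O(D^{-1/4})$.
\end{proofof}

That argument started from equilibrium. From an arbitrary state we use instead
that a constant time is enough for a hub to win over its tame neighbours.

\medskip
\begin{proofof}{Lemma \ref{settle}}
Let $v$ be a hub of degree $D$ and let $u$ be a tame neighbour of $v$. In the
zero field model on the tree $T_u\cup\{v\}$, the mean of $\sigma_u$ given
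$\sigma_v=1$ is $\theta$. This is an average over the spins at depth $\ell$. By
Lemma~\ref{influence} and the definition of tameness, the mean is still at least
$3\theta/4$ if those spins are all fixed to be $-1$. Consider the dynamics on
$T_u$ started from all minus, with $v$ frozen at $+1$ and the vertices at depth
$\ell$ frozen at $-1$. There are finitely many rooted trees on at most $K$
vertices. So there is a constant $t_0$ such that, after time $t_0$, the spin at
$u$ has mean at least $\theta/2$ for every tame $u$.

For $t\in\mathbb{R}$, let $\xi_u(t)$ be the spin at $u$ obtained by running this
dynamics with the updates in $[t-t_0,t)$. Set $\xi_u(t)=-1$ if $u$ is not tame.
For fixed $t$ these spins are independent of one another and of the updates at
$v$. Their sum has mean at least $(7/8)(\theta/2)D-\theta D/8\ge\theta D/4$. By
Hoeffding's inequality it is very likely to exceed $\theta D/8$. So it is very
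likely that an update of $v$ at time $t$ would give $+1$ if the neighbours had
the spins $\xi_u(t)$. Call the update {\em safe} if this holds, and if the same
holds with plus and minus interchanged throughout. The expected number of unsafe
updates of hubs in $[0,2s]$ is at most $2s|H|e^{-cL}$, which is negligible.

Suppose that, in the dynamics on $G$, the spin of $v$ is $+1$ throughout
$[t-t_0,t)$. By monotonicity each neighbour $u$ has spin at least $\xi_u(t)$
just before time $t$. So a safe update at time $t$ leaves $v$ unchanged. The
same is true for $-1$. Now with probability at least
$1-|H|(1-e^{-t_0})^{\lfloor s/t_0\rfloor}$, each hub has an interval of length
$t_0$ in $[0,s]$ during which it is not updated. If all its updates in $[0,2s]$
are safe, then by induction it keeps its spin from that interval until time
$2s$.

So there is $c_1>0$ such that, from every starting state, the probability that
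some hub changes its spin in $[s,2s]$ is at most $e^{-2c_1L}$. Let $\Omega_0$ be
the set of states from which some hub changes its spin in $[0,s]$ with
probability at most $e^{-c_1L}$. By the Markov property and Markov's inequality,
the state at time $s$ lies outside $\Omega_0$ with probability at most
$e^{-c_1L}$.
\end{proofof}

\section{Decoupling the Hubs}\label{Decouple}

It remains to prove Lemma~\ref{reduce}. We use one comparison three times. Let
$A$ be a set of vertices of degree at most $M$. Let $Y^+$ and $Y^-$ start from
all plus and all minus on $A$, and follow the updates on $A$. Outside $A$ let
them be frozen at boundary conditions $\eta^+\ge\eta^-$ which differ only on a
set $W$. Then $Y^+\ge Y^-$. After time $\tau(M)$ each is within $n^{-2}$ of its
stationary law, by Lemma~\ref{bulk}. So by Lemma~\ref{influence}, for every
$U\subseteq A$,
\begin{equation}\label{compare}
\sum_{w\in U}\p[Y^+_t(w)\ne Y^-_t(w)]\le\frac2n+I(U,W)\qquad(t\ge\tau(M)).
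\end{equation}
Any process which follows the updates on $A$, and stays between $\eta^-$ and
$\eta^+$ outside $A$, lies between $Y^-$ and $Y^+$.

The first application provides the shielding sphere around each hub.

\begin{claim}\label{shield}
It is very likely that the following holds for every hub $v$. All processes
which follow the updates on $B(v,r_2-1)-v$ from time $0$ agree on
$\partial B(v,r_1)$ throughout $[s,t_+]$.
\end{claim}
\begin{proof}
Take $A=B(v,r_2-1)-v$, $U=\partial B(v,r_1)$ and $\eta^\pm\equiv\pm1$. We may
take $M=M_n$, so that $\tau(M)=s$. We split $W$ into $\{v\}$ and the rest. By
(\ref{I}), Lemma~\ref{paths} and~(\ref{radii}),
\[
I(U,W)\le\rho^{r_1}\ln^3n+\kappa^{r_1}\rho^{r_2-r_1}\ln^6n\le b^{-3L+o(L)}.
\]
A disagreement at $w$ lasts until $w$ is next updated. By the strong Markov
property,
\[
\p\big[Y^+_t(w)\ne Y^-_t(w)\mbox{ for some }t\in[s,t_+]\big]\le
e\int_s^{t_++1}\p[Y^+_t(w)\ne Y^-_t(w)]\,dt.
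\]
We sum this over $w\in U$ using~(\ref{compare}), and then over the hubs. As
$t_+=b^{2L}$, the total is at most $b^{-L+o(L)}$.
\end{proof}

The second shows that if a hub keeps its spin for time $s$, then the spins
around it forget everything else.

\begin{claim}\label{near}
Fix $i\in\{1,3\}$ and a time $a$. It is very likely that the following holds for
every hub $v$ and both signs $z$. All processes which, during $[a,a+s]$, have
spin $z$ at $v$ and follow the updates on $B(v,r_{i+1}-1)-v$, agree on
$B(v,r_i)$ at time $a+s$.
\end{claim}
\begin{proof}
Start the comparison at time $a$, with $A=B(v,r_{i+1}-1)-v$ and $U=B(v,r_i)-v$.
Let $\eta^\pm$ equal $z$ at $v$ and $\pm1$ elsewhere. Now $v\notin W$, so
$I(U,W)\le\kappa^{r_i}\rho^{r_{i+1}-r_i}\ln^6n$. This is negligible
by~(\ref{radii}), and we sum~(\ref{compare}) over $v$ and $z$.
\end{proof}

The third deals with the rest of the graph.

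\begin{claim}\label{far}
Fix $t\ge t_-$. It is very likely that all processes which follow the updates on
$V\setminus B(H,r_2)$ during $[0,t]$ agree on $V\setminus B(H,r_3)$ at time $t$.
\end{claim}
\begin{proof}
Take $W=B(H,r_2)$, $A=V\setminus W$, $U=V\setminus B(H,r_3)$ and
$\eta^\pm\equiv\pm1$. The set $A$ contains no hub, so~(\ref{compare}) applies
from time $t_-$ on. Moreover
$I(U,W)\le|H|\kappa^{r_2}\rho^{r_3-r_2}\ln^6n$, which is negligible.
\end{proof}

\begin{proofof}{Lemma \ref{reduce}}
Fix $t\in[t_-,t_+]$, and note that $t\ge2s$. For $\zeta\in\{-1,1\}^H$ we define
a random configuration $\Phi(\zeta)$ as follows.
\begin{itemize}
\item On $V\setminus B(H,r_3)$ it is the state at time $t$ of the process which
starts from all plus at time $0$, follows the updates on $V\setminus B(H,r_2)$,
and is frozen elsewhere.
\item On $B(v,r_3)$, for a hub $v$, it is the state at time $t$ of the process
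which starts at time $t-s$ with spin $\zeta_v$ at $v$ and $+1$ elsewhere,
follows the updates on $B(v,r_4-1)-v$, and is frozen elsewhere.
\end{itemize}
Let $\Psi_t(\zeta,\cdot)$ be the law of $\Phi(\zeta)$. This is an extension
kernel. The random map $\Phi$ uses none of the updates in
$B(H,r_2)\times[0,t-s]$.

Let $X$ be the dynamics on $G$ started from $y\in\Omega_0$. For each hub $v$,
let $Z^v$ be the zero field dynamics on $\Gamma_v$, driven by the same updates
as $X$. We start it from the Ising measure of $\Gamma_v$ conditioned on
$\sigma_v=y_v$, independently of everything else. The trees $\Gamma_v$ are
disjoint, so the processes $Z^v$ are independent. Each vertex of $B(v,r_2-1)$
has the same neighbours in $\Gamma_v$ as in $G$, so $Z^v$ follows the updates on
$B(v,r_2-1)$. (To apply the claims, extend $Z^v$ arbitrarily outside
$\Gamma_v$.)

By the symmetry between plus and minus, the flip times of $v$ in $Z^v$ have the
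same law as in the stationary chain on $\Gamma_v$, where they occur at rate
$\gamma_{\deg(v)}/2$. So it is very likely that, for every hub $v$, the process
$Z^v$ does not flip $v$ during $[0,s]$ or $[t-s,t]$. As $y\in\Omega_0$, it is
also very likely that $X$ flips no hub during $[0,s]$. Suppose that these events
occur. Suppose also that the events of Claims~\ref{shield} and~\ref{far} occur,
and that of Claim~\ref{near} for $(i,a)=(1,0)$ and $(i,a)=(3,t-s)$.

By Claim~\ref{near}, $X$ and $Z^v$ agree on $B(v,r_1)$ at time $s$. By
Claim~\ref{shield} they agree on $\partial B(v,r_1)$ throughout $[s,t]$. They
use the same updates inside this sphere, so they agree on $B(v,r_1)$ throughout
$[s,t]$. In particular, during $[t-s,t]$ the spin of $X$ at $v$ is constant and
equal to
\[
\zeta_v:=Z^v_{t-s}(v).
\]
By Claim~\ref{near} again, $X_t=\Phi(\zeta)$ on each ball $B(v,r_3)$. By
Claim~\ref{far} the same holds outside these balls. So it is very likely that
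$X_t=\Phi(\zeta)$.

The vector $\zeta$ depends only on the initial states of the $Z^v$ and on the
updates in $B(H,r_2)\times[0,t-s]$, so it is independent of $\Phi$. Its
coordinates are independent, and by symmetry $\ex[\zeta_v]=y_vC_v(t-s)$. By
Lemma~\ref{hub}, and as $\lambda_vs$ is negligible, this differs negligibly from
$y_ve^{-\lambda_vt}$. Summing over the $e^{o(L)}$ hubs, the law of $\zeta$ is at
negligible distance from $\pi_t^y$. Hence the law of $X_t$ is at negligible
distance from $\pi_t^y\Psi_t$.
\end{proofof}

\section{Concluding Remarks}

We have seen that, at any temperature above the critical one, the Ising dynamics
on $G_{n,d/n}$ converges to equilibrium like a product of two-state chains, one
for each vertex of nearly maximum degree. To first order the rate of each chain
depends only on that degree. The slowest of them gives the relaxation time. The
mixing time is decided by the vertices of degree $\Delta-O(1)$, whose number is
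a power of $\ln n$, and this accounts for both the cutoff and the factor
$\ln\ln n$.

We have kept $d$ and $\beta$ fixed. At $d\tanh\beta=1$ the mixing time is a
power of $n$ or more~\cite{PS2}, so the hubs must stop being the slowest part of
the system as $\beta$ approaches this point with $n$. It would be interesting to
know where this happens, and also what happens when $d$ grows. With non-zero
fields we have proved only the upper bound of Theorem~\ref{fields}. Finally,
Section~\ref{Decouple} relies on monotonicity, and a different argument would be
needed for the Potts model or for colourings.

\end{document}
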